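\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=.8in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\ms}{\mathbb{S}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\vb}[1]{\mathbf{#1}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\av}[1]{\langle #1\rangle}
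\renewcommand{\rho}{\varrho}
\renewcommand{\phi}{\varphi}
\allowdisplaybreaks

\title[From rigid discs to the compressible Vlasov-Navier-Stokes equations]{Derivation of the two-dimensional compressible Vlasov-Navier-Stokes equations from randomly forced rigid discs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ rigid discs of the critical radius $e^{-N}$, subject to thermal noise, which move with the no-slip condition in a planar viscous compressible fluid at fixed Mach number. For independent initial positions and velocities, we show that with high probability the discs do not collide, and that finite energy weak solutions converge at an algebraic rate to the solution of the compressible Vlasov-Fokker-Planck-Navier-Stokes system, as long as the latter is regular. The noise may vanish in the limit. The friction coefficient is not that of Stokes: it depends on the bulk viscosity.
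\end{abstract}

\maketitle

\section{Introduction}
A cloud of small particles acts on a viscous fluid through a friction force. For fixed obstacles in an incompressible fluid, this was made precise by Allaire \cite{Allaire}. In the plane, $N$ obstacles of radius $a$ are invisible if $|\log a|\gg N$, and they produce Brinkman's friction term if $|\log a|\sim N$. For the evolutionary compressible Navier-Stokes equations with adiabatic exponent $\gamma>2$, Ne\v casov\'a and Oschmann \cite{NO} proved the first of these two statements. At the critical size, the published results for compressible fluids \cite{BO,BLMO} send the Mach number to zero, so that the limit is incompressible. Results on a small \emph{moving} body in a compressible fluid \cite{BN,FRZ} show that the body is negligible.

In a spray or an aerosol, the particles have critical size and move as well. The standard model couples the fluid equations to a kinetic equation by a friction term; for a compressible gas, see Mellet and Vasseur \cite{MV}. Deriving such models from the motion of solid bodies is a well-known problem even for the Stokes equations. The friction term was obtained for prescribed positions and velocities in \cite{DGR}. The coupled dynamics in a Stokes flow was treated for very small inertia in \cite{HS}, and for monokinetic data in \cite{HMS}. Other derivations concern incompressible limits and start either from Brownian point particles with a postulated, regularized drag force \cite{FLR,GOPR} or from Boltzmann equations \cite{BDGR,LX}.

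In this paper we derive the compressible model in two dimensions. We start from the Navier-Stokes equations, the no-slip condition, and Newton's laws with a Langevin force, whose strength may tend to zero. No drag law is postulated, no separation of the particles is assumed, and the velocity distribution need not be monokinetic. The friction coefficient turns out to be
\begin{equation}\label{kappa}
\kappa=4\pi\mu\,\frac{\mu+\eta}{2\mu+\eta},
\end{equation}
where $\mu$ and $\eta$ are the shear and bulk viscosities. This is the resistance of the Lam\'e operator. It is smaller than the Stokes value $4\pi\mu$, and independent of the density.

There are two main difficulties. The first is the pressure. The solenoidal cut-off functions of \cite{Bravin,NO} eliminate it, but they do not identify the drag. We have to show that the pressure near a disc is much smaller than the viscous stress, although the momentum equation alone allows them to be comparable. For this we use that the pressure is transported by the flow, together with a Gr\"onwall argument in the logarithm of the distance to the disc. The second difficulty is that discs may collide. We exclude this by Girsanov's theorem, whose cost is controlled by a relative energy estimate.\\

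\paragraph{\textbf{Notation.}} We work on $\T^2=\R^2/\mathbb Z^2$, with distance $|x-x'|$, and $N$ is always large. We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$ with $C$ independent of $N$. An event is \emph{likely} if its complement has probability $O(N^{-1/10})$. The norm of $L^q$ in space is $\|\cdot\|_q$, and $\av{\phi}_r(x)$ is the mean of $\phi$ over $B_r(x)$. Poincar\'e's inequality on dyadic annuli gives, for concentric balls of radii $r_0\leq r_1\leq r_2$,
\begin{equation}\label{means}
\begin{split}
|\av{\phi}_{r_0}-\av{\phi}_{r_2}|^2&\lesssim \Big(1+\log\frac{r_2}{r_0}\Big)\|\nabla\phi\|_{L^2(B_{r_2})}^2,\\
\int_{B_{r_2}\setminus B_{r_1}}\frac{|\phi-\av{\phi}_{r_0}|^2}{|y|^2}\dd y&\lesssim\Big(1+\log\frac{r_2}{r_1}\Big)\Big(1+\log\frac{r_2}{r_0}\Big)\|\nabla\phi\|_{L^2(B_{r_2})}^2 .
\end{split}
\end{equation}

\section{The model, weak solutions, and the main results}
\subsection{The discs, the fluid, and the limit system}
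We consider $N$ homogeneous discs $B_a(X_i(t))\subset\T^2$ of radius $a=e^{-N}$ and mass $1/N$, with velocities $V_i$ and angular velocities $\Omega_i$, where $\Omega_i(0)=0$. The pressure and the viscous stress are
\[
p=p(\rho)=\rho^\gamma,\qquad \ms(\nabla\vu)=\mu(\nabla\vu+\nabla\vu^T-\div\vu\,\Id)+\eta\div\vu\,\Id,\qquad \gamma>2,\ \mu>0,\ \eta\geq0 .
\]
The Langevin force is given by Gaussian kicks at the times $t_n=n\tau$. Let $W_i$ be independent planar Brownian motions, let $\sigma_N>0$, and put
\[
\beta_i(t)=\sqrt{2\sigma_N}\,W_i(t_n)\ \text{ for } t\in[t_n,t_{n+1}),\qquad \Delta_i^n=\beta_i(t_n)-\beta_i(t_{n-1}).
\]
The step $\tau$ is any number with
\[
0<\tau\leq d_N:=\exp(-N^{199/200}).
\]
All estimates are uniform in $\tau$, so the force may be arbitrarily close to white noise. With $\vb n$ the normal pointing into the fluid, the equations are
\begin{equation}\label{micro}
\begin{cases}
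\del_t\rho+\div(\rho\vu)=0 &\text{outside the discs},\\
\del_t(\rho\vu)+\div(\rho\vu\otimes\vu)+\nabla p=\div\ms(\nabla\vu)&\text{outside the discs},\\
\vu=V_i+\Omega_i(x-X_i)^\perp&\text{on }\overline{B_a(X_i)},\\
\dot X_i=V_i,\quad \frac1N\frac{\mathrm d}{\mathrm dt}(V_i-\beta_i)=\int_{\del B_a(X_i)}(\ms-p\Id)\vb n,\\
\frac{a^2}{2N}\dot\Omega_i=\int_{\del B_a(X_i)}(x-X_i)^\perp\cdot(\ms-p\Id)\vb n .
\end{cases}
\end{equation}
We extend $\rho$ by zero to the discs and write $P_i=V_i-\beta_i$. The limit system, with $\sigma\geq0$ and $\kappa$ from \eqref{kappa}, is
\begin{equation}\label{limit}
\begin{cases}
\del_tf+\xi\cdot\nabla_xf+\kappa\div_\xi((\vu_*-\xi)f)=\sigma\Delta_\xi f,\\
\del_t\rho_*+\div(\rho_*\vu_*)=0,\\
\del_t(\rho_*\vu_*)+\div(\rho_*\vu_*\otimes\vu_*)+\nabla p(\rho_*)=\div\ms(\nabla\vu_*)+\vb g,\qquad \vb g=\kappa\int_{\R^2}(\xi-\vu_*)f\dd\xi .
\end{cases}
\end{equation}
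A solution on $[0,T]$ is called \emph{regular} if $\rho_*,\vu_*\in C^1([0,T]\times\T^2)$, $\rho_*>0$, $\nabla^2\vu_*$ is bounded, $f$ is continuous, each $f(t)$ is a probability density, and $(1+|\xi|)^8(f+|\Delta_\xi f|)$ is bounded. For the theory of strong solutions to such systems, see \cite{CKL,LS,BEH}.

\subsection{Weak solutions and main results}
Fix $T>0$. Let $T_N$ be the first time at which two centres are at distance at most $d_N$, with $T_N=T$ if this does not happen in $[0,T]$. We need solutions only up to $T_N$, so no collision law is involved.

\begin{defin}\label{def}
We call $(\rho,\vu,(X_i,V_i)_i)$ a \emph{finite energy weak solution} of \eqref{micro} if the following holds on $[0,T_N]$.
\begin{itemize}
\item We have $0\leq\rho\in C_tL^1\cap L^\infty_tL^\gamma$ and $\vu\in L^2_tH^1$, and $\rho\vu$ is weakly continuous in $L^{2\gamma/(\gamma+1)}$. Moreover $\dot X_i=V_i$, the $P_i$ are continuous, and $\rho=0$, $\vu=V_i+\Omega_i(x-X_i)^\perp$ in $B_a(X_i)$.
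\item For $G(\rho)=\rho$, and for all $G\in C^1([0,\infty))$ with $|G|+\rho|G'|\leq C(1+\rho^{\gamma/2})$,
\begin{equation}\label{ren}
\del_tG(\rho)+\div(G(\rho)\vu)+(\rho G'(\rho)-G(\rho))\div\vu=0\quad\text{in }\mathcal D'((0,T_N)\times\T^2).
\end{equation}
\item For all $t'<t''$ and every Lipschitz field $\phi$ which equals a vector $\phi_i(t)$ near the $i$-th disc,
\begin{equation}\label{mom}
\Big[\int\rho\vu\cdot\phi+\frac1N\sum_iP_i\cdot\phi_i\Big]_{t'}^{t''}=\int_{t'}^{t''}\!\!\Big(\int\rho\vu\cdot\del_t\phi+(\rho\vu\otimes\vu+p\Id-\ms(\nabla\vu)):\nabla\phi\dd x+\frac1N\sum_iP_i\cdot\dot\phi_i\Big)\dd t .
\end{equation}
\item With $H(\rho)=\rho^\gamma/(\gamma-1)$ and $E=\int(\frac12\rho|\vu|^2+H(\rho))+\frac1{2N}\sum_i|V_i|^2$, we have for all $t$
\begin{equation}\label{EI}
E(t)+\int_0^t\!\!\int\ms(\nabla\vu):\nabla\vu\leq E(0)+\frac1N\sum_i\sum_{0<t_n\leq t}\Big(V_i(t_n-)\cdot\Delta_i^n+\frac12|\Delta_i^n|^2\Big).
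\end{equation}
\end{itemize}
Let $\cF_n$ be the (completed) $\sigma$-algebra generated by the initial data and the $W_i|_{[0,t_n]}$. A random solution is \emph{adapted} if $(\rho,\vu,X_i,P_i)$, restricted to $[0,t_{n+1}\wedge T_N]$, is $\cF_n$-measurable for every $n$.
\end{defin}

Between two kicks, these are properties of the weak solutions introduced by Feireisl \cite{Fe}; see also \cite[Section~2]{FRZ}. We have dropped the balance of angular momentum and the rotational energy, which only enlarges the class. Adaptedness says that the solution does not anticipate future kicks, as is the case when one restarts at each $t_n$ with a measurable selection. The existence theorem \cite[Theorem~4.1]{Fe} is written for bounded domains in $\R^3$ and $\gamma>3/2$. We do not repeat its construction on $\T^2$: our results concern all solutions, and the proofs use only Definition~\ref{def}.

We compare the discs with the independent stochastic characteristics
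\begin{equation}\label{char}
\mathrm dY_i=Z_i\dd t,\qquad \mathrm dZ_i=\kappa(\vu_*(t,Y_i)-Z_i)\dd t+\sqrt{2\sigma_N}\dd W_i,\qquad (Y_i,Z_i)(0)=(X_i,V_i)(0).
\end{equation}

\begin{theorem}\label{main}
Let $\gamma>2$ and $\sigma\geq0$, let $(\rho_*,\vu_*,f)$ be a regular solution of \eqref{limit} on $[0,T]$, and let
\[
|\sigma_N-\sigma|\leq N^{-1/100}\leq\sigma_N .
\]
Let the $(X_i,V_i)(0)$ be independent of each other and of the Brownian motions, with law $f(0)$. Let $(\rho,\rho\vu)(0)=(\rho_*,\rho_*\vu_*)(0)$ outside the discs. Then, for every adapted finite energy weak solution of \eqref{micro}, the following holds with probability at least $1-CN^{-1/10}$. All centres keep a distance larger than $d_N$ on $[0,T]$, so that $T_N=T$, and
\begin{equation}\label{rate}
\begin{split}
\sup_{t\leq T}\Big(\int_{\T^2}\rho|\vu-\vu_*|^2+|\rho-\rho_*|^\gamma\dd x&+\frac1N\sum_i\big(|X_i-Y_i|^2+|V_i-Z_i|^2\big)\Big)\\
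&+\int_0^T\|\vu-\vu_*\|_2^2\dd t\leq CN^{-1/51}.
\end{split}
\end{equation}
The constant $C$ does not depend on $N$, on $\tau$, or on the weak solution. In particular, for every $t\leq T$, the measure $\frac1N\sum_i\delta_{(X_i,V_i)(t)}$ converges to $f(t)$ in probability in the quadratic Wasserstein distance.
\end{theorem}

The choice $\sigma_N=\sigma>0$ gives the Vlasov-Fokker-Planck model of \cite{MV}. The choice $\sigma_N=N^{-1/100}$ gives the compressible Vlasov-Navier-Stokes system. The core of the proof is the following drag law, which is deterministic and needs neither small data nor a regular limit. Throughout, we put
\[
R=N^{-21},\qquad h=N^{-22},\qquad \vb w_i=\av{\vu}_R(X_i)-V_i .
\]

\begin{theorem}\label{drag}
Let $\gamma>2$. Consider a finite energy weak solution, with arbitrary initial data and arbitrary (possibly zero) kicks, such that
\begin{equation}\label{bounds}
\sup_{t\leq T_N}E(t)+\int_0^{T_N}\|\vu\|_{H^1}^2\dd t\lesssim1 .
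\end{equation}
Let $I=[t',t'']\subset[0,T_N]$ be an interval of length at least $h$ on which $|X_j-X_i|>2R$ for all $j\neq i$. Then
\[
\Big|P_i(t'')-P_i(t')-\kappa\int_I\vb w_i\dd t\Big|\lesssim N^{-1/50}\Big(|I|\int_I\big(1+N\|\nabla\vu\|^2_{L^2(B_R(X_i))}\big)\dd t\Big)^{1/2}.
\]
\end{theorem}

\begin{rem}
The exponents are not optimized. The lower bound on $\sigma_N$ is used only to keep the discs apart (Sections~\ref{sec:enc} and \ref{sec:coll}). We do not prove Theorem~\ref{main} for $\sigma_N=0$. As in \cite{NO}, the condition $\gamma>2$ makes the inertia of the fluid negligible near a disc.
\end{rem}

\section{Uniform bounds}
The event $T_N=0$ has probability $O(N^2d_N^2)$, and we discard it. Put $\nu=\mu+\eta$. Integration by parts on the torus shows
\begin{equation}\label{form}
\fa(\phi,\psi):=\int\ms(\nabla\phi):\nabla\psi=\int\nu\div\phi\div\psi+\mu\curl\phi\curl\psi,\qquad \fa(\phi,\phi)\geq\mu\|\nabla\phi\|_2^2 .
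\end{equation}

\begin{lemma}\label{lem:en}
Under the assumptions of Theorem~\ref{main}, the bound \eqref{bounds} is likely.
\end{lemma}
\begin{proof}
The variables $E(0)$ and $\frac1N\sum_i\sum_{t_n\leq T}|\Delta_i^n|^2$ have bounded means and variances $O(1/N)$. The remaining term in \eqref{EI}, stopped at $T_N$, is a martingale. Taking expectations in \eqref{EI} gives, inductively in $n$, a uniform bound for the mean of $1_{\{t_n\leq T_N\}}\frac1N\sum_i|V_i(t_n-)|^2$. Since the kicks are independent, the martingale has variance $O(1/N)$. By Doob's inequality, it is likely that the right-hand side of \eqref{EI} stays bounded. We conclude by \eqref{form} and the Poincar\'e inequality
\begin{equation}\label{poinc}
\|\phi\|_{H^1}\lesssim\|\nabla\phi\|_2+\Big|\int\rho\phi\Big|,
\end{equation}
which holds because $\int\rho\gtrsim1$ and $\|\rho\|_2\lesssim1$.
\end{proof}

Note that \eqref{bounds} implies $|V_i|\lesssim N^{1/2}$. For the characteristics, put $\vb s_i=\vu_*(t,Y_i)-Z_i$ and $Z_i^*=1+\sup_{t\leq T}|Z_i|$.

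\begin{lemma}\label{lem:ref}
The following is likely. For all $i$ and $t,t'\leq T$,
\begin{equation}\label{refb}
|W_i(t)-W_i(t')|\leq N|t-t'|^{1/3},\qquad Z_i^*\leq N^{1/3},\qquad \frac1N\sum_j(Z_j^*)^2\lesssim1 .
\end{equation}
Moreover, there is $\epsilon(t)\geq0$ with $\int_0^T\epsilon\lesssim N^{-1/5}$ such that, for all $t$, all $x_1,\dots,x_N\in\T^2$ and all $\phi\in H^1$,
\begin{equation}\label{disc}
\Big|\frac\kappa N\sum_i\vb s_i\cdot\av{\phi}_R(x_i)+\int\vb g\cdot\phi\Big|^2\lesssim\Big((\log N)^2\Big(\frac1N\sum_i|x_i-Y_i|^2+\epsilon(t)\Big)+N^{-1/50}\Big)\|\phi\|_{H^1}^2 .
\end{equation}
\end{lemma}
\begin{proof}
The $C^{1/3}$ norm of $W_i$ and the variable $Z_i^*$ have bounded fourth moments. This gives \eqref{refb}.

Let $f_N(t)$ be the law of $(Y_i,Z_i)(t)$. The difference $f_N-f$ solves the linear kinetic equation with field $\vu_*$, diffusion $\sigma_N$, zero initial datum, and source $(\sigma_N-\sigma)\Delta_\xi f$. As $e^{Ct}(1+|\xi|^2)^{-4}$ is a supersolution, Duhamel's formula gives $|f_N-f|\lesssim N^{-1/100}(1+|\xi|)^{-8}$.

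Suppose first that $x_i=Y_i$. The functionals $\phi\mapsto\kappa\vb s_i\cdot\av\phi_R(Y_i)$ are independent elements of $H^{-1}$, of norm $O(|\vb s_i|\sqrt{\log N})$ by \eqref{means}. Their mean is $-\vb g+O(N^{-1/100})$. The squared $H^{-1}$ distance $\epsilon_1(t)$ between their average and this mean has expectation $O(N^{-1}\log N)$.

To pass to general $x_i$, let $\Upsilon_t=\frac1N\sum_i|\vb s_i|^2\delta_{Y_i}$, and divide $\T^2$ into squares $K$ of side $\ell_0\sim N^{-1/10}$. Then $\Upsilon_t(K)\lesssim(1+\epsilon_2(t))\ell_0^2$ for all $K$, where
\[
\epsilon_2=\ell_0^{-2}\Big(\sum_K|\Upsilon_t(K)-\mathbb E\Upsilon_t(K)|^2\Big)^{1/2},\qquad \mathbb E\epsilon_2\lesssim\ell_0^{-2}N^{-1/2}\lesssim N^{-3/10}.
\]
Let $\ell_i$ be the smallest number of the form $2^j\ell_0$, $j\geq0$, which exceeds $4|x_i-Y_i|$. By \eqref{means}, applied to the periodic extension of $\phi$,
\[
|\av\phi_R(x_i)-\av\phi_R(Y_i)|\lesssim\sqrt{\log N}\,\|\nabla\phi\|_{L^2(B_{\ell_i}(Y_i))}.
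\]
There are $O(\log N)$ possible values $\ell$ of $\ell_i$. Hence
\begin{align*}
\Big(\frac1N\sum_i|\vb s_i||\av\phi_R(x_i)-\av\phi_R(Y_i)|\Big)^2&\lesssim\log N\Big(\frac1N\sum_i\ell_i^2\Big)\sum_\ell\ell^{-2}\int|\nabla\phi(x)|^2\,\Upsilon_t(B_\ell(x))\dd x\\
&\lesssim(\log N)^2\Big(\frac1N\sum_i|x_i-Y_i|^2+\ell_0^2\Big)(1+\epsilon_2)\|\nabla\phi\|_2^2 .
\end{align*}
Since distances on $\T^2$ are bounded, \eqref{disc} holds with $\epsilon=\ell_0^2+\epsilon_1+\epsilon_2$. By Markov's inequality, the bound on $\int\epsilon$ is likely.
\end{proof}

\section{Suitable test functions}\label{sec:test}
This section and the next are deterministic and assume \eqref{bounds}. We fix one disc, drop its index, and use the variables
\[
y=x-X(t),\qquad \hat y=y/|y|,\qquad s=\log(|y|/a),\qquad \vv=\vu-V .
\]
In these variables \eqref{ren} holds with $\vv$ in place of $\vu$, and $\av{\vv}_a=0$.

For $4\leq S\leq\log(R/a)$, choose a smooth function $\fy(s)$ with $\fy=1$ for $s\leq1$, $\fy=0$ for $s\geq S$, $\fy'=-1/S$ on $[2,S-1]$, and $|\fy'|+|\fy''|\lesssim1/S$. Define
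\begin{gather*}
k=\fy+\tfrac12\fy',\qquad \theta=\frac{\mu}{\mu+\nu}\leq\frac12,\\
\Phi_S=\fy\,\Id+\fy'\,\hat y^\perp\otimes\hat y^\perp,\qquad \Psi_S=(1-\theta)\Phi_S+\theta(\fy\,\Id+\fy'\,\hat y\otimes\hat y).
\end{gather*}
The matrix $\Id-\Phi_S$ is a smooth version of the solenoidal cut-off of \cite{Bravin,NO}. The matrix $\Psi_S$ is modelled on Kelvin's solution of the Lam\'e system.

\begin{lemma}\label{lem:cor}
Both $\Phi_S$ and $\Psi_S$ equal $\Id$ in $B_{2a}$, vanish outside $B_{ae^S}$, and have gradients of $L^2$ norm $O(S^{-1/2})$. Also $\av{\Psi_S}_{ae^S}=O(1/S)$. For $\vb e\in\R^2$ and $\phi\in H^1$,
\begin{gather}
\div(\Phi_S\vb e)=0,\qquad \div(\Psi_S\vb e)=2\theta k'(s)\frac{\vb e\cdot y}{|y|^2},\label{divs}\\
\fa(\phi,\Psi_S\vb e)=-\frac\kappa S\,\vb e\cdot\big(\av\phi_{ae^S}-\av\phi_a\big)+O\Big(\frac{|\vb e|}S\|\nabla\phi\|_{L^2(B_{ae^S})}\Big).\label{lame}
\end{gather}
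\end{lemma}
\begin{proof}
The first assertions follow from $|\nabla\Phi_S|+|\nabla\Psi_S|\lesssim1/(S|y|)$. The field $\Phi_S\vb e=\nabla^\perp(\fy\,\vb e\cdot y^\perp)$ is solenoidal. The field $(\fy\,\Id+\fy'\hat y\otimes\hat y)\vb e=\nabla(\fy\,\vb e\cdot y)$ is a gradient. Their sum is $2k\vb e$. Therefore
\[
\div(\Psi_S\vb e)=2\theta\div(k\vb e),\qquad\curl(\Psi_S\vb e)=2(1-\theta)\curl(k\vb e),
\]
which gives \eqref{divs}. Since $2\nu\theta=2\mu(1-\theta)=\kappa/(2\pi)$, formula \eqref{form} yields
\[
\fa(\phi,\Psi_S\vb e)=\frac\kappa{2\pi}\int\nabla(\phi\cdot\vb e)\cdot\nabla k\dd y=\kappa\int_0^Sk'(s)\,\vb e\cdot\bar\phi'(s)\dd s,
\]
where $\bar\phi(s)$ is the mean of $\phi$ over the circle $|y|=ae^s$. We have $k'=-1/S$ on $[2,S-1]$ and $|k'|\lesssim1/S$. Both $\|\bar\phi'\|_{L^2(0,S)}$ and the differences between circle and ball means are $O(\|\nabla\phi\|_{L^2(B_{ae^S})})$. This proves \eqref{lame}.
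\end{proof}

Fix $q_0\in(\frac\gamma{\gamma-1},2)$ and put $\vartheta=2/q_0-1\in(0,1-\frac2\gamma)$. For $I=[t',t'']$ and a field $\psi(t,y)$, define
\[
\cM(\psi)=\int_I\!\int(\ms(\nabla\vu)-p\Id):\nabla\psi,\qquad \|\psi\|_*=\|\nabla\psi\|_{L^\infty(I;L^2)}+\|\del_t\psi\|_{L^2(I;L^2)} .
\]

\begin{lemma}\label{lem:in}
Let $\psi$ be supported in $B_r$, equal to a constant vector $\vb e$ in $I\times B_{2a}$, and have bounded divergence. If the other centres stay outside $B_{2r}$ during $I$, then
\[
\Big|\cM(\psi)+\frac1N\vb e\cdot(P(t'')-P(t'))\Big|\lesssim Nr^\vartheta\|\psi\|_* .
\]
\end{lemma}
\begin{proof}
For smooth $\psi$, equation \eqref{mom} shows that the quantity to be estimated is
\[
\int_I\!\int\rho\vu\cdot(\del_t\psi+\vv\cdot\nabla\psi)-\Big[\int\rho\vu\cdot\psi\Big]_{t'}^{t''}.
\]
For the first term, use $1/\gamma+1/q_0<1$, the embedding of $H^1$ into all $L^q$ with $q<\infty$, the bound $|V|\lesssim N^{1/2}$, and $\|\cdot\|_{L^{q_0}(B_r)}\lesssim r^\vartheta\|\cdot\|_2$. The second term is bounded by $\|\rho\vu\|_{2\gamma/(\gamma+1)}\|\psi\|_{2\gamma/(\gamma-1)}\lesssim r^{1-1/\gamma}\|\nabla\psi\|_2$. The general case follows by mollification. The pressure term converges because $\div\psi$ is bounded.
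\end{proof}

Define $\vb A_i(t)$ by $\vb A_i\cdot\vb e=-N\fa(\vu,\Phi_{N/2}(\cdot-X_i)\vb e)$. The balls $B_{2\sqrt a}(X_i)$ are disjoint up to time $T_N$. The last two lemmas thus give Newton's law on $[0,T_N]$ in the form
\begin{equation}\label{newton}
P_i(t)=P_i(0)+\int_0^t\vb A_i+\fr_i(t),\qquad |\vb A_i|^2\lesssim N\|\nabla\vu\|^2_{L^2(B_{\sqrt a}(X_i))},\qquad|\fr_i|\leq a^{\vartheta/3}.
\end{equation}

\section{Pressure estimates and the drag law}\label{sec:drag}
We now prove Theorem~\ref{drag}. Put
\[
\delta(t)^2=\frac1N+\|\nabla\vu\|_{L^2(B_R)}^2,\qquad D=\int_I\delta^2\dd t,\qquad\text{so that}\quad N^{-23}\leq D\lesssim1 .
\]
We group the scales into blocks. Let
\[
M=N^{9/10},\qquad S_*=N-M\log N-3M,\qquad\omega=\vartheta/10 .
\]
For $S\in[M,S_*]$, the block $\{S<s<S+3M\}$ has radii $r_-=ae^S$ and $r_+=ae^{S+3M}\leq e^{-M\log N}$. Thus $N^Cr_+^c\leq e^{-M}$ for any fixed $c,C>0$, and $e^{-M}$ is smaller than $N^{-C}D$. In this block we truncate the pressure by
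\[
b=b_S(\rho)=\frac{\Lambda p}{\Lambda+p},\qquad\Lambda=\Lambda_S=r_+^{-1-\omega}.
\]
Then $0\leq b\leq\min(p,\Lambda)$, $0\leq\rho b'\leq\gamma b$, and $p-b=pb/\Lambda$. We call a function $\vb m(t)$ \emph{$S$-admissible} if
\[
\sup_I|\vb m|\lesssim r_+^{-\omega},\qquad r_-\|\dot{\vb m}\|_{L^2(I)}\leq r_+^{-2\omega}.
\]
Finally, $\zeta_{\rm out}$ is a standard cut-off function which equals $1$ for $|y|\leq r_+^{1/3}/2$ and $0$ for $|y|\geq r_+^{1/3}$.

We begin with a local form of the effective viscous flux identity of Lions \cite{Lions}.

\begin{lemma}\label{lem:evf}
Let $\chi(s)\geq0$ be supported in $[S,S+3M]$, with $\chi+|\chi'|\lesssim1$, and let $\vb m(t)=\frac1{2\pi}\int b\chi\frac{y}{|y|^2}\dd y$. Then $\vb m$ is $S$-admissible,
\begin{equation}\label{mb}
|\vb m|\leq\frac1{2\pi}\Big(\frac\pi2\int\chi\dd s\Big)^{1/2}\Big(\int b^2\chi\dd y\Big)^{1/2},
\end{equation}
and, for both $\Xi=\Phi_S$ and $\Xi=\Psi_S$,
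\begin{equation}\label{evf}
\int_I\!\int(p-\nu\div\vu)\,b\chi=\cM(\Xi\vb m)+O\big(e^{-M}(1+\|b\chi\|_{L^2(I;L^2)})\big).
\end{equation}
Moreover,
\begin{equation}\label{crude}
\int_I\!\int_{\{S+M/2<s<S+5M/2\}}pb\lesssim D .
\end{equation}
\end{lemma}
\begin{proof}
Since $b\geq0$, we have $2\pi\,\vb m\cdot\vb e\leq\int b\chi(\vb e\cdot y)_+|y|^{-2}$ for every unit vector $\vb e$. The Cauchy-Schwarz inequality and $\int_0^{2\pi}(\cos\alpha)_+^2\dd\alpha=\pi/2$ give \eqref{mb}.

Let $\phi=\nabla\Delta^{-1}(b\chi)$ on $\R^2$, so that $\phi(t,0)=-\vb m(t)$. We have $|\vb m|+\|\nabla\phi\|_2\lesssim\Lambda r_+=r_+^{-\omega}$. By \eqref{ren},
\[
\del_t(b\chi)=-\div(b\chi\vv)+F,\qquad F=b\,\vv\cdot\nabla\chi-(\rho b'-b)\chi\div\vv .
\]
By \eqref{means}, $\|b\chi\vv\|_2+r_+\|F\|_2\lesssim N\Lambda r_+\delta$. As $F$ is supported in $B_{r_+}$, we have $\|\nabla\Delta^{-1}F\|_{L^2(B_1)}\lesssim N^{1/2}r_+\|F\|_2$. Hence
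\[
\|\del_t\phi\|_{L^2(I\times B_1)}\lesssim N^2r_+^{-\omega}.
\]
The field $\phi$ is harmonic in $B_{r_-}$, so $r_-|\dot{\vb m}|\lesssim\|\del_t\phi\|_{L^2(B_{r_-})}$. Thus $\vb m$ is admissible.

In $B_{r_-}$ the field $\phi$ is also solenoidal. Write $\phi+\vb m=\nabla^\perp\Theta$ there, with $\Theta(t,0)=0$. Let $\zeta_{\rm in}$ be a cut-off function which equals $1$ in $B_{2a}$ and is supported in $B_{3a}$. The field
\[
\psi=\zeta_{\rm out}\phi+\Xi\vb m-\nabla^\perp(\zeta_{\rm in}\Theta)
\]
vanishes in $B_{2a}$ and has bounded divergence. The bounds above and interior estimates for harmonic functions give $\|\psi\|_*\lesssim r_+^{-2\omega}$. Since $\vartheta/3>2\omega$, Lemma~\ref{lem:in} shows $\cM(\psi)=O(e^{-M})$.

For $|y|\geq r_+^{1/3}/2$, we have $|\nabla(\zeta_{\rm out}\phi)|\lesssim\Lambda r_+^{4/3}\leq e^{-M}$. Hence, by \eqref{form},
\[
\cM(\zeta_{\rm out}\phi)=\int_I\!\int(\nu\div\vu-p)b\chi+O(e^{-M}).
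\]
The last term of $\psi$ is solenoidal, so it does not see the pressure. Its gradient has $L^2$ norm $O(a\sup_{B_{3a}}|\nabla\phi|)=O(e^{-S}\|b\chi\|_2)$. As $S\geq M$, this proves \eqref{evf}.

Now take $\chi\leq1$ equal to $1$ on $[S+M/2,S+5M/2]$, and $\Xi=\Phi_S$. Put $\tilde Q=\int_I\int pb\chi$, which is finite. The term $\cM(\Phi_S\vb m)$ contains no pressure. By \eqref{mb} and $b^2\leq pb$, it is $O((M/S)^{1/2}(D\tilde Q)^{1/2})$. So \eqref{evf} gives $\tilde Q\lesssim(D\tilde Q)^{1/2}+e^{-M}$, and \eqref{crude} follows.
\end{proof}

Estimate \eqref{crude} says that the pressure is at most comparable to the viscous stress. To improve it, we use that functions of the density have a small net flux towards the disc.

\begin{lemma}\label{lem:flux}
Let $G\in C^1([0,\infty))$ satisfy $|G|+\rho|G'|\lesssim(pb)^{1/2}$, and fix $\hat\chi\in C_c^\infty((1,2))$. Then
\[
\Big|\int_I\!\int G(\rho)\,\hat\chi\Big(\frac{s-S}M\Big)\frac{\vv\cdot y}{|y|^2}\Big|\lesssim N^{3/4}(\log N)\,D .
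\]
\end{lemma}
The proof is in Appendix~\ref{app}. For comparison, the Cauchy-Schwarz inequality gives only $(MN)^{1/2}D$.

Fix $0\leq\chi_0\in C_c^\infty((1,2))$ with $\int\chi_0=1$, and define
\[
\chi_S=\chi_0\Big(\frac{s-S}M\Big),\qquad q(S)^2=\frac1M\int_I\!\int p\,b_S\,\chi_S .
\]
By \eqref{crude}, $Mq^2\lesssim D$.

\begin{lemma}\label{lem:pr}
If $\vb m$ is $S$-admissible, then
\[
-\int_I\!\int p\div(\Psi_S\vb m)\leq\frac{\|\vb m\|_{L^2(I)}}S\Big(\sqrt{\frac\pi2}\int_M^Sq(S')\dd S'+C(MD)^{1/2}\Big)+Ce^{-M}.
\]
\end{lemma}
\begin{proof}
Let $J=[M,S-4M/\omega]$, which may be empty, and $w(s)=\frac1M\int_J\chi_{S'}(s)\dd S'$. Then $0\leq w\leq1$, and $w$ is supported in $[2,S-1]$. Moreover, $w=1$ on $[1,S]\setminus\Sigma$, where $\Sigma\subset[1,S]$ consists of at most two intervals of length $O(M)$. By \eqref{divs}, $2\theta\leq1$ and $p\geq0$,
\[
-p\div(\Psi_S\vb m)\leq\frac1S\,p\,w\,\frac{(\vb m\cdot y)_+}{|y|^2}+\frac CS\,1_\Sigma(s)\frac{p|\vb m|}{|y|}.
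\]

Let an interval of $\Sigma$ correspond to the radii $r_1<r_2\leq r_-$. We use the radial multiplier of Morawetz type
\[
\psi=|\vb m(t)|\,\zeta_{\rm out}\,\big(\min(|y|,r_2)-r_1\big)_+\frac y{|y|^2}.
\]
It vanishes in $B_{2a}$ and satisfies $\|\nabla\psi\|_2\lesssim M^{1/2}|\vb m|$ and $\|\psi\|_*\lesssim Nr_+^{-2\omega}$. Its divergence is $|\vb m||y|^{-1}1_{\{r_1<|y|<r_2\}}+O(e^{-M})$. Lemma~\ref{lem:in} therefore gives
\[
\int_I\!\int 1_\Sigma\frac{p|\vb m|}{|y|}\lesssim\|\vb m\|_{L^2(I)}(MD)^{1/2}+e^{-M}.
\]

For $S'\in J$, split $p=b_{S'}+pb_{S'}/\Lambda_{S'}$. As in the proof of \eqref{mb},
\[
\frac1M\int_I\!\int b_{S'}\chi_{S'}\frac{(\vb m\cdot y)_+}{|y|^2}\leq\sqrt{\frac\pi2}\,\|\vb m\|_{L^2(I)}\,q(S').
\]
On the support of $\chi_{S'}$, we have $|\vb m|/(\Lambda_{S'}|y|)\lesssim e^{3M-\omega(S-S')}\leq e^{-M}$. By \eqref{crude}, the second part of $p$ thus contributes $O(e^{-M})$. Integrating over $S'\in J$ finishes the proof.
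\end{proof}

\begin{lemma}\label{lem:q}
We have $\int_M^{S_*}q(S)\dd S\lesssim N^{-1/50}(ND)^{1/2}$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:evf} with $\chi=\chi_S$ and $\Xi=\Psi_S$. Writing $q=q(S)$, we obtain
\begin{gather}
Mq^2=\nu\int_I\!\int b\chi_S\div\vu+\int_I\fa(\vu,\Psi_S\vb m)-\int_I\!\int p\div(\Psi_S\vb m)+O(e^{-M}),\label{three}\\
\|\vb m\|_{L^2(I)}\leq\frac1{2\pi}\sqrt{\frac\pi2}\,Mq .\label{mq}
\end{gather}

For the first term, let $\Pi(\rho)=\rho\int_0^\rho b(z)z^{-2}\dd z$, so that $\rho\Pi'-\Pi=b$. If $p\leq\Lambda$, then $\Pi\lesssim p$. If $p\geq\Lambda$, then $\Pi\lesssim\Lambda(p/\Lambda)^{1/\gamma}\leq(\Lambda p)^{1/2}$. Thus $\Pi+\rho\Pi'\lesssim(pb)^{1/2}$. By \eqref{ren} and Lemma~\ref{lem:flux} with $\hat\chi=\chi_0'$,
\[
\int_I\!\int b\chi_S\div\vu=\int_I\!\int\Pi\,\vv\cdot\nabla\chi_S-\Big[\int\Pi\chi_S\Big]_{t'}^{t''}=O\Big(\frac{N^{3/4}\log N}M\,D\Big).
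\]
For the boundary terms, we used that at every time
\begin{equation}\label{ends}
\int_{B_{r_+}}(pb)^{1/2}\dd y\lesssim r_+\Lambda^{1/2}\leq e^{-M}.
\end{equation}

For the second term, \eqref{lame} gives $\fa(\vu,\Psi_S\vb m)=-\frac\kappa S\vb m\cdot\av\vv_{r_-}+O(|\vb m|\delta/S)$. By the definition of $\vb m$ and \eqref{means},
\[
\vb m\cdot\av\vv_{r_-}=\frac1{2\pi}\int b\chi_S\frac{\vv\cdot y}{|y|^2}\dd y+O\Big(M\delta\Big(\int b^2\chi_S\dd y\Big)^{1/2}\Big).
\]
The first integral is again a flux. Lemma~\ref{lem:flux} with $G=b$, together with $S\geq M$, yields
\[
\Big|\int_I\fa(\vu,\Psi_S\vb m)\Big|\lesssim\frac{N^{3/4}\log N}M\,D+\frac{Mq}S(MD)^{1/2}.
\]

The third term is estimated by Lemma~\ref{lem:pr} and \eqref{mq}. Put $\Gamma(S)=\int_M^Sq+C_1(MD)^{1/2}$, with $C_1$ large. Then \eqref{three} becomes
\[
Mq^2\leq Mq\,\frac{\Gamma(S)}{4S}+C\frac{N^{3/4}\log N}M\,D,\qquad\text{hence}\qquad\Gamma'=q\leq\frac\Gamma{4S}+C\frac{N^{3/8}(D\log N)^{1/2}}M .
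\]
We integrate this inequality for $S^{-1/4}\Gamma$, starting from $S=M$. The result is
\[
\Gamma(S_*)\lesssim\Big(\frac NM\Big)^{1/4}(MD)^{1/2}+\frac{N^{11/8}(D\log N)^{1/2}}M\lesssim N^{-1/40}(\log N)^{1/2}(ND)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{drag}]
Let $\vb e$ be a unit vector. By Lemma~\ref{lem:in} with $\psi=\Psi_{S_*}\vb e$,
\[
\vb e\cdot(P(t'')-P(t'))=-N\int_I\fa(\vu,\Psi_{S_*}\vb e)+N\int_I\!\int p\div(\Psi_{S_*}\vb e)+O(e^{-M}).
\]
By Lemma~\ref{lem:pr} with $\vb m=\pm\vb e$ and Lemma~\ref{lem:q}, the pressure term is $O(N^{-1/50}(|I|ND)^{1/2})$. Since $N-S_*\lesssim M\log N$, formulas \eqref{lame} and \eqref{means} give
\[
-N\fa(\vu,\Psi_{S_*}\vb e)=\kappa\,\vb e\cdot\vb w+O\big((M\log N)^{1/2}\delta\big).
\]
It remains to integrate over $I$ and to note that $(M\log N)^{1/2}\lesssim N^{1/2-1/50}$.
\end{proof}

\section{Convergences and absence of collisions}
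We now prove Theorem~\ref{main}. We work on the likely events of Lemmas~\ref{lem:en} and \ref{lem:ref}.

\subsection{Close encounters are short}\label{sec:enc}
Call an interval $[jh,(j+1)h]\subset[0,T_N]$, $j\in\mathbb N_0$, \emph{good} if all mutual distances of the centres exceed $2R$ on it. Let $\cT$ be the part of $[0,T_N]$ which is not covered by good intervals.

\begin{lemma}\label{lem:enc}
It is likely that $|\cT|\leq1/N$.
\end{lemma}
\begin{proof}
Since $|V_i|\lesssim N^{1/2}$ and $h=R/N$,
\[
|\cT|\leq h+\sum_{i<j}\big|\{t\leq T_N:|X_i-X_j|\leq3R\}\big| .
\]
We use a short-time Gaussian approximation in the spirit of \cite{DR}. Let $\ell=N^{-12}$, so that $R=\ell^{7/4}$. Fix $i\neq j$ and $t\geq2\ell$, and let $t_m$ be the last kick time not exceeding $t-\ell$. If $t\leq T_N$, then \eqref{newton} gives
\[
X_i(t)-X_j(t)=\mathcal X+\mathcal N+O\big(\ell^{3/2}\|\vb A_i-\vb A_j\|_{L^2(t-2\ell,t)}+a^{\vartheta/3}\big).
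\]
Here $\mathcal X$ is the $\cF_m$-measurable prediction by free flight from time $t_m$. The vector $\mathcal N$ is the contribution of the later kicks. It is Gaussian, independent of $\cF_m$, and has covariance at least $c\sigma_N\ell^3\Id$.

As $\int_0^{T_N}|\vb A_i|^2\lesssim N$, the times with $\|\vb A_i-\vb A_j\|^2_{L^2(t-2\ell,t)}>\ell^{1/2}$ form a set of measure $O(N\ell^{1/2})$. At any other time, $|X_i-X_j|\leq3R$ implies $|\mathcal X+\mathcal N|\lesssim R$ on $\T^2$. For fixed $t$, the latter event has probability $O(R^2/(\sigma_N\ell^3))=O(\ell^{1/2}/\sigma_N)$. Summing over the pairs, the expectation of $|\cT|$ on the event \eqref{bounds} is $O(N^3\ell^{1/2})=O(N^{-3})$. Markov's inequality finishes the proof.
\end{proof}

\subsection{The relative energy}
Put
\[
\vb z_i=P_i-P_i(0)-\kappa\int_0^t\vb s_i,\qquad \vb e_i=\vu_*(t,X_i)-V_i+\vb z_i-\vb s_i .
\]
By \eqref{char} and \eqref{refb}, $\vb z_i=V_i-Z_i+O(N\tau^{1/3})$. Therefore $|\vb e_i|\lesssim|X_i-Y_i|+N\tau^{1/3}$. We define
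\begin{gather*}
\cE=\int\frac12\rho|\vu-\vu_*|^2+H(\rho)-H(\rho_*)-H'(\rho_*)(\rho-\rho_*)\dd x+\frac1{2N}\sum_i|\vb z_i|^2,\\
\mathcal Y=\frac1N\sum_i|X_i-Y_i|^2 .
\end{gather*}
Since $\gamma>2$, we have $\|\rho-\rho_*\|_2^2+\|\rho-\rho_*\|_\gamma^\gamma\lesssim\cE$. Also $\cE(0)\lesssim Na^2$.

\medskip\noindent\emph{Step 1: the relative energy inequality.} The function $V_i-\fr_i$ has derivative $\vb A_i$ between the kicks and jumps $\Delta_i^n$. Computing the change of its square, we rewrite \eqref{EI} as
\[
\Big[\int\frac12\rho|\vu|^2+H(\rho)\Big]_0^t+\int_0^t\fa(\vu,\vu)\leq-\frac1N\sum_i\int_0^t\vb A_i\cdot V_i+\frac1N\sum_i\sum_{0<t_n\leq t}\fr_i(t_n)\cdot\Delta_i^n+O(N^{-1}).
\]
The variable $\fr_i(t_n)$ is $\cF_{n-1}$-measurable. Replace it by zero when $t_n>T_N$ or $|\fr_i(t_n)|>a^{\vartheta/3}$, which changes nothing on our event. The double sum then becomes a martingale with exponentially small variance. So it is likely to be $O(N^{-1})$, uniformly in $t$.

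Next we test \eqref{mom} with $\vu_*$, made constant near the discs as in \cite{FRZ}:
\[
\phi=\vu_*+\sum_i\zeta_{\rm in}(x-X_i)\big(\vu_*(t,X_i)-\vu_*\big).
\]
The correction has bounded gradient and time derivative $O(N^{1/2})$, and it is supported in a set of measure $O(Na^2)$. Its contribution to the pressure term is $O(\int_0^t\cE+Na^2)$. Its contributions to the other fluid terms are exponentially small, by \eqref{bounds}. By \eqref{newton}, the terms with $P_i$ combine to $\frac1N\sum_i\int_0^t\vb A_i\cdot\vu_*(t,X_i)$ on the left-hand side, up to an exponentially small error.

We subtract this identity from the energy inequality, and test the continuity equation with $\frac12|\vu_*|^2-H'(\rho_*)$. Using \eqref{limit}, the standard relative energy computation \cite{FJN} produces the dissipation $\fa(\vu-\vu_*,\vu-\vu_*)$ and the remainder
\begin{align*}
&-\int\vb g\cdot(\vu-\vu_*)-\int\frac{\rho-\rho_*}{\rho_*}(\div\ms(\nabla\vu_*)+\vb g)\cdot(\vu-\vu_*)-\frac1N\sum_i\vb A_i\cdot(V_i-\vu_*(t,X_i))\\
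&-\int\rho(\vu-\vu_*)\otimes(\vu-\vu_*):\nabla\vu_*-\int\big(p(\rho)-p(\rho_*)-p'(\rho_*)(\rho-\rho_*)\big)\div\vu_* .
\end{align*}
The second line is $O(\cE)$. Finally, $\vb z_i-\fr_i$ has derivative $\vb A_i-\kappa\vb s_i$. Adding the resulting identity for $\frac1{2N}\sum_i|\vb z_i|^2$, we find for $t\leq T_N$
\begin{equation}\label{REI}
\cE(t)+\int_0^t\fa(\vu-\vu_*,\vu-\vu_*)\leq\int_0^t\mathcal R+C\int_0^t\big(\cE+\cE^{1/2}\|\vu-\vu_*\|_2\big)+\frac CN,
\end{equation}
where
\[
\mathcal R=\frac1N\sum_i\big(\vb A_i\cdot(\vb s_i+\vb e_i)-\kappa\vb z_i\cdot\vb s_i\big)-\int\vb g\cdot(\vu-\vu_*).
\]

\medskip\noindent\emph{Step 2: inserting the drag law.} By \eqref{newton}, $\frac1N\sum_i|\vb A_i|^2\lesssim\|\nabla\vu\|_2^2$. On good intervals the balls $B_R(X_i)$ are disjoint, so \eqref{means} gives the same bound for $\frac1N\sum_i|\vb w_i|^2$. We also have $|\vb s_i+\vb e_i|\lesssim Z_i^*$. In particular $|\mathcal R|\lesssim1+\|\vu\|_{H^1}$. By Lemma~\ref{lem:enc}, the set $\cT$ contributes $O(N^{-1/2})$ to $\int\mathcal R$.

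By \eqref{refb}, the function $\vb s_i+\vb e_i=\vu_*(t,X_i)-Z_i+O(N\tau^{1/3})$ oscillates by $O(N^{-6})$ on an interval of length $h$. We freeze it on each good interval $I$ and apply Theorem~\ref{drag}. Denoting by $D_i(I)$ the corresponding quantity $D$, we get
\begin{align*}
\frac1N\sum_{i,I}\Big|\int_I(\vb A_i-\kappa\vb w_i)\cdot(\vb s_i+\vb e_i)\Big|&\lesssim N^{-1/50}\Big(\frac TN\sum_i(Z_i^*)^2\Big)^{1/2}\Big(\sum_{i,I}D_i(I)\Big)^{1/2}+\frac1N\\
&\lesssim N^{-1/50}.
\end{align*}
An incomplete interval ending at $t$ contributes $O(h^{1/2})$. Thus, outside $\cT$, we may replace $\vb A_i$ by $\kappa\vb w_i$ in $\int_0^t\mathcal R$.

\medskip\noindent\emph{Step 3: the dissipation near the discs.} Let $L=\log(R/a)=N-21\log N$, and put
\[
\vb U=-\sum_i\Psi_L(\cdot-X_i)\vb w_i\ \text{ for }t\notin\cT,\qquad\vb U=0\ \text{ for }t\in\cT,\qquad\hat\vu=\vu-\vu_*-\vb U .
\]
Then $\|\vb U\|_2\lesssim R\|\nabla\vu\|_2$, and $\fa(\vu_*,\vb U)$ obeys the same bound. Let $t\notin\cT$. We apply \eqref{lame} with $\phi=\vu$ and with $\phi=\vb U$. It shows that both $\fa(\vu,\vb U)$ and $\fa(\vb U,\vb U)$ equal $\frac\kappa N\sum_i|\vb w_i|^2+O(N^{-1/2}\|\nabla\vu\|_2^2)$. Therefore
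\begin{equation}\label{split}
\begin{split}
\fa(\vu-\vu_*,\vu-\vu_*)&=\fa(\hat\vu,\hat\vu)+2\fa(\vu-\vu_*,\vb U)-\fa(\vb U,\vb U)\\
&\geq\mu\|\nabla\hat\vu\|_2^2+\frac\kappa N\sum_i|\vb w_i|^2-CN^{-1/2}(1+\|\nabla\vu\|_2^2).
\end{split}
\end{equation}
The sum in \eqref{split} cancels the leading part of $\mathcal R$. Indeed, let $\vb d_i=\av\vu_R(X_i)-\vu_*(t,X_i)$. Then $\vb w_i=(\vb d_i-\vb z_i)+\vb s_i+\vb e_i$, so that
\[
\vb w_i\cdot(\vb s_i+\vb e_i)-\vb z_i\cdot\vb s_i-|\vb w_i|^2=-|\vb d_i-\vb z_i|^2-\vb e_i\cdot(\vb d_i-\vb z_i)-\vb s_i\cdot\vb d_i\leq\tfrac14|\vb e_i|^2-\vb s_i\cdot\vb d_i .
\]
By Lemma~\ref{lem:cor}, $\vb d_i=\av{\hat\vu}_R(X_i)+O(R+|\vb w_i|/N)$. Hence \eqref{REI} gives
\[
\cE(t)+\int_0^t\|\nabla\hat\vu\|_2^2\lesssim N^{-1/50}+\int_0^t\Big(\cE+\mathcal Y+\cE^{1/2}\|\hat\vu\|_2+\Big|\frac\kappa N\sum_i\vb s_i\cdot\av{\hat\vu}_R(X_i)+\int\vb g\cdot\hat\vu\Big|\Big).
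\]

\medskip\noindent\emph{Step 4: Gr\"onwall's argument.} By \eqref{poinc}, $\|\hat\vu\|_{H^1}\lesssim\|\nabla\hat\vu\|_2+\cE^{1/2}+R\|\nabla\vu\|_2$. We apply \eqref{disc} and Young's inequality. With $\lambda=(\log N)^{2/3}$, we obtain
\[
\cE(t)+\int_0^t\|\nabla\hat\vu\|_2^2\lesssim\mathcal G(t):=N^{-1/50}+\int_0^t(\cE+\lambda^3\mathcal Y).
\]
The loss $\lambda^3$ is harmless, because positions are integrals of velocities. Indeed,
\[
\dot{\mathcal Y}\leq\lambda\mathcal Y+\frac1{\lambda N}\sum_i|V_i-Z_i|^2\leq\lambda\mathcal Y+\frac C\lambda\mathcal G,\qquad\text{so}\qquad\frac{\mathrm d}{\mathrm dt}(\mathcal G+\lambda^2\mathcal Y)\leq C\lambda(\mathcal G+\lambda^2\mathcal Y).
\]
As $e^{C\lambda T}=N^{o(1)}$, we conclude that it is likely that
\begin{equation}\label{stopped}
\sup_{t\leq T_N}(\cE+\mathcal Y)+\int_0^{T_N}\|\hat\vu\|_{H^1}^2\lesssim N^{-1/51}.
\end{equation}
This implies \eqref{rate}, with $T_N$ in place of $T$.

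\subsection{Absence of collisions}\label{sec:coll}
The energy bound gives only $\int|\vb A_i|^2\lesssim N$, which is too weak for the argument below. Estimate \eqref{stopped} improves it. We insert $\vu=\vu_*+\vb U+\hat\vu$ in \eqref{newton} and use \eqref{means}:
\[
|\vb A_i|^2\lesssim1+|\vb w_i|^2+N\|\nabla\hat\vu\|_2^2,\qquad|\vb w_i|^2\lesssim\log N\,\|\vu\|_{H^1}^2+(Z_i^*)^2+N\cE .
\]
Let $\mathcal H$ be the intersection of all likely events used so far. On $\mathcal H$, for all $i,j$,
\begin{equation}\label{budget}
\int_0^{T_N}|\vb A_i|^2+|\vb A_j|^2\dd t<K_N:=N^{51/52}.
\end{equation}

Fix $i\neq j$. Let $T'$ be the minimum of $T_N$ and the first time at which the integral in \eqref{budget} reaches $K_N$. On $\mathcal H$ we have $T'=T_N$. For $l\in\{i,j\}$, put
\[
\alpha_l^n=\int_{t_{n-1}\wedge T'}^{t_n\wedge T'}\vb A_l\dd t,\qquad\hat X_l(t)=X_l(0)+tV_l(0)+\sum_{0<t_n\leq t}(t-t_n)(\Delta_l^n+\alpha_l^n).
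\]
By \eqref{newton}, on $\mathcal H$ we have $|X_l-\hat X_l|\lesssim a^{\vartheta/3}+\tau K_N^{1/2}\lesssim Nd_N$ up to time $T_N$. Recall also that $|V_l|\lesssim N^{1/2}$. So if $\mathcal H$ occurs and $|X_i-X_j|(T_N)\leq d_N$, then the event
\[
\mathcal C=\big\{|\hat X_i(t)-\hat X_j(t)|\leq CNd_N\ \text{ for some }t\in d_N\mathbb N_0\cap[0,T]\big\}
\]
occurs as well.

By adaptedness, $\alpha_l^n$ is $\cF_{n-1}$-measurable. Moreover $\sum_{l,n}|\alpha_l^n|^2\leq\tau K_N$. Define the probability measure
\[
\mathrm d\mathbb Q=\exp\Big(-\frac1{2\sigma_N\tau}\sum_l\sum_{0<t_n\leq T}\Big(\alpha_l^n\cdot\Delta_l^n+\frac12|\alpha_l^n|^2\Big)\Big)\mathrm d\mathbb P .
\]
This is Girsanov's transformation in discrete time. Under $\mathbb Q$, the variables $\Delta_l^n+\alpha_l^n$ are independent centred Gaussians. They are independent of the initial data, whose law is unchanged. Hence $\hat X_i(t)$ and $\hat X_j(t)$ are independent under $\mathbb Q$. Their densities are bounded by $\sup_x\int f(0,x-t\xi,\xi)\dd\xi\lesssim1$. Therefore
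\[
\mathbb Q(\mathcal C)\lesssim d_N^{-1}(Nd_N)^2=N^2d_N .
\]
On the other hand, $\mathbb E_{\mathbb Q}(\mathrm d\mathbb P/\mathrm d\mathbb Q)^2=\mathbb E_{\mathbb P}(\mathrm d\mathbb P/\mathrm d\mathbb Q)\leq\exp(K_N/(2\sigma_N))$. By the Cauchy-Schwarz inequality,
\[
\mathbb P(\mathcal C)\lesssim N\exp\Big(-\frac12N^{199/200}+\frac14N^{51/52+1/100}\Big).
\]
Since $\frac{51}{52}+\frac1{100}<\frac{199}{200}$, the sum over all pairs is $O(N^{-1})$. Thus it is likely that all distances exceed $d_N$ on $[0,T]$. Then $T_N=T$, and \eqref{stopped} gives \eqref{rate}.

Finally, replacing $\sigma_N$ by $\sigma$ in \eqref{char} changes $(Y_i,Z_i)$ by $O(|\sqrt{\sigma_N}-\sqrt\sigma|)$ in $L^2(\mathbb P)$, and yields independent processes with law $f(t)$. The convergence of the empirical measure follows from \eqref{rate} and the law of large numbers, as in the coupling method of \cite{Sz}. Theorem~\ref{main} is proved.\qed

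\appendix
\section{The flux of renormalized densities}\label{app}
We prove Lemma~\ref{lem:flux}, in the notation of Section~\ref{sec:drag}. The idea is to split $G$ by its values. Small values have a small net flux, because little of them is produced inside a ball. Large values occupy little area. As $\vv$ is only square integrable in time, the threshold has to follow the speed of the flow.

Put $c(\rho)=(pb)^{1/2}$, and note that $0\leq\rho c'\leq\gamma c$. Fix a smooth function $\zeta_0$ with values in $[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[\log2,\infty)$. For $s'\in[S+M,S+2M]$, put
\[
r=ae^{s'},\qquad\zeta(y)=\zeta_0(s-s'),\qquad \mathcal A_r=B_{4r}\setminus B_{r/N}.
\]
We claim that
\begin{equation}\label{claim}
\Big|\int_I\!\int G(\rho)\,\vv\cdot\nabla\zeta\Big|\lesssim N^{3/4}\int_I\!\int_{\mathcal A_r}c^2+N^{-1/4}D .
\end{equation}

Let us first deduce the lemma. We multiply by $\hat\chi((s'-S)/M)$ and integrate in $s'$. Each point lies in $\mathcal A_r$ for a set of $s'$ of length $O(\log N)$. By \eqref{crude}, the right-hand side thus gives $O(N^{3/4}(\log N)D)$. On the left, $\nabla\zeta=\zeta_0'(s-s')y/|y|^2$ and
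\[
\int\hat\chi\Big(\frac{s'-S}M\Big)\zeta_0'(s-s')\dd s'=-\hat\chi\Big(\frac{s-S}M\Big)+O\Big(\frac1M\Big)1_{[S+M,S+2M+1]}(s).
\]
By \eqref{crude} and \eqref{means}, the last term contributes $O((N/M)^{1/2}D)$. So it suffices to prove \eqref{claim}.

\medskip\noindent\emph{Time windows.} Let $\bar\vv=\av\vv_{4r}$. Then $\|\vv-\bar\vv\|_{L^2(B_{4r})}\lesssim r\delta$, and $|\bar\vv|\leq C_0N^{1/2}\delta$ for some $C_0\geq1$. Since $N^{1/2}\delta\geq1$ and $|I|\gg r$, we can divide $I$ into consecutive intervals $J_n$ with
\[
\frac r4\leq\int_{J_n}C_0N^{1/2}\delta\dd t\leq\frac r2 .
\]
Put $\lambda_n=N^{-3/4}/|J_n|$ and $D_n=\int_{J_n}\delta^2$. By the Cauchy-Schwarz inequality, $r^2\lesssim N|J_n|D_n$. Hence, for all $n$ and $m$,
\begin{equation}\label{win}
\lambda_nr\int_{J_m}\delta\dd t\lesssim N^{-1/2}\lambda_nr^2\lesssim N^{-1/4}D_n .
\end{equation}

During a window, the density is essentially translated. Let $F$ be a renormalizing function, let $g\in C^1$ be supported in $\overline{B_{2r}}$, and let $\bar t,t\in J_n$. Put $g_t(y)=g(y-\int_{\bar t}^t\bar\vv)$; the shift is at most $r/2$. By \eqref{ren},
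\begin{equation}\label{frozen}
\Big|\int F(\rho(\bar t))g-\int F(\rho(t))g_t\Big|\lesssim\big(\|g\|_\infty+r\|\nabla g\|_\infty\big)\int_{J_n}\big\||F|+\rho|F'|\big\|_{L^2(\operatorname{supp}g_{\tilde t})}\,\delta\dd\tilde t .
\end{equation}
On $J_n$, we split $G=G_n+(G-G_n)$, where $G_n=G\,\zeta_0(\log(c/\lambda_n))$. Then
\[
|G_n|+\rho|G_n'|\lesssim\min(c,\lambda_n),\qquad|G-G_n|\lesssim c^2/\lambda_n .
\]

\medskip\noindent\emph{Large values.} Apply \eqref{frozen} with $F=G-G_n$ and $g=\nabla\zeta$, and average over $t\in J_n$. The supports of $g_t$ lie in $\mathcal A_r$, and $1/(\lambda_n|J_n|)=N^{3/4}$. We get
\[
r\sup_{J_n}\Big|\int(G-G_n)\nabla\zeta\Big|\lesssim N^{3/4}\int_{J_n}\!\int_{\mathcal A_r}c^2+\int_{J_n}\|c\|_{L^2(\mathcal A_r)}\delta .
\]
Now write $\vv=\bar\vv+(\vv-\bar\vv)$, and use $\int_{J_n}|\bar\vv|\leq r$ and Young's inequality. This gives
\[
\Big|\int_{J_n}\!\int(G-G_n)\,\vv\cdot\nabla\zeta\Big|\lesssim N^{3/4}\int_{J_n}\!\int_{\mathcal A_r}c^2+N^{-3/4}D_n .
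\]

\medskip\noindent\emph{Small values.} By \eqref{ren} and \eqref{win},
\[
\int_{J_n}\!\int G_n\,\vv\cdot\nabla\zeta=\Big[\int G_n\zeta\Big]_{\del J_n}+\int_{J_n}\!\int(\rho G_n'-G_n)\zeta\div\vv=\Big[\int G_n\zeta\Big]_{\del J_n}+O(N^{-1/4}D_n).
\]
It remains to sum the boundary terms. Those at the ends of $I$ are $O(e^{-M})$, by \eqref{ends}. Let $\bar t$ be the common endpoint of two neighbouring windows $J_n$ and $J_m$, labelled so that $\lambda_n\leq\lambda_m$. It contributes $\pm\int F(\rho(\bar t))\zeta$, where $F=G_m-G_n$. We have
\[
|F|\lesssim\min(c^2/\lambda_n,\lambda_m),\qquad\rho|F'|\lesssim\lambda_m .
\]
Apply \eqref{frozen} with $g=\zeta$ on the longer window $J_n$, and average over $t\in J_n$. We bound $|F|$ by $c^2/\lambda_n$ in $\mathcal A_r$ and by $\lambda_m$ in $B_{r/N}$. With \eqref{win}, this yields
\[
\Big|\int F(\rho(\bar t))\zeta\Big|\lesssim N^{3/4}\int_{J_n}\!\int_{\mathcal A_r}c^2+\frac{\lambda_mr^2}{N^2}+\lambda_mr\int_{J_n}\delta\lesssim N^{3/4}\int_{J_n}\!\int_{\mathcal A_r}c^2+N^{-1/4}D_m .
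\]
Each window has at most two neighbours. Summing all contributions proves \eqref{claim}.\qed

\begin{thebibliography}{99}
\bibitem{Allaire} G.~Allaire, \emph{Homogenization of the Navier-Stokes equations in open sets perforated with tiny holes. I, II}, Arch. Rational Mech. Anal. \textbf{113} (1990), 209--259 and 261--298.
\bibitem{BEH} A.~Baradat, L.~Ertzbischoff, and D.~Han-Kwan, \emph{Multiphasic formulation of Vlasov equations and applications}, arXiv:2609.12659.
\bibitem{BLMO} P.~Bella, F.~Lemming, R.~Marziani, and F.~Oschmann, \emph{Brinkman's law as $\Gamma$-limit of compressible low Mach Navier-Stokes equations and application to randomly perforated domains}, arXiv:2505.11213.
\bibitem{BO} P.~Bella and F.~Oschmann, \emph{Homogenization and low Mach number limit of compressible Navier-Stokes equations in critically perforated domains}, J. Math. Fluid Mech. \textbf{24} (2022), no.~79.
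\bibitem{BDGR} E.~Bernard, L.~Desvillettes, F.~Golse, and V.~Ricci, \emph{A derivation of the Vlasov-Navier-Stokes model for aerosol flows from kinetic theory}, arXiv:1608.00422.
\bibitem{Bravin} M.~Bravin, \emph{Ad hoc test functions for homogenization of compressible viscous fluid with application to the obstacle problem in dimension two}, J. Evol. Equ. \textbf{24} (2024).
\bibitem{BN} M.~Bravin and \v S.~Ne\v casov\'a, \emph{On the vanishing rigid body problem in a viscous compressible fluid}, arXiv:2011.05040.
\bibitem{CKL} M.~Chae, K.~Kang, and J.~Lee, \emph{Global classical solutions for a compressible fluid-particle interaction model}, J. Hyperbolic Differ. Equ. \textbf{10} (2013), 537--562.
\bibitem{DR} A.~Debussche and M.~Romito, \emph{Existence of densities for the 3D Navier-Stokes equations driven by Gaussian noise}, Probab. Theory Related Fields \textbf{158} (2014), 575--596.
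\bibitem{DGR} L.~Desvillettes, F.~Golse, and V.~Ricci, \emph{The mean-field limit for solid particles in a Navier-Stokes flow}, J. Stat. Phys. \textbf{131} (2008), 941--967.
\bibitem{Fe} E.~Feireisl, \emph{On the motion of rigid bodies in a viscous compressible fluid}, Arch. Ration. Mech. Anal. \textbf{167} (2003), 281--308.
\bibitem{FJN} E.~Feireisl, B.~J.~Jin, and A.~Novotn\'y, \emph{Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier-Stokes system}, J. Math. Fluid Mech. \textbf{14} (2012), 717--730.
\bibitem{FRZ} E.~Feireisl, A.~Roy, and A.~Zarnescu, \emph{On the motion of a small rigid body in a viscous compressible fluid}, arXiv:2208.07933.
\bibitem{FLR} F.~Flandoli, M.~Leocata, and C.~Ricci, \emph{The Navier-Stokes-Vlasov-Fokker-Planck system as a scaling limit of particles in a fluid}, J. Math. Fluid Mech. \textbf{23} (2021).
\bibitem{GOPR} L.~Gouden\`ege, C.~Olivera, G.~Planas, and A.~Richard, \emph{Quantitative approximation of the Vlasov(-Fokker-Planck)-Navier-Stokes system by stochastic particle systems}, arXiv:2604.18871.
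\bibitem{HMS} R.~M.~H\"ofer, A.~Mecherbet, and R.~Schubert, \emph{Derivation of the monokinetic Vlasov-Stokes equations}, arXiv:2511.14612.
\bibitem{HS} R.~M.~H\"ofer and R.~Schubert, \emph{Sedimentation of particles with very small inertia II: Derivation, Cauchy problem and hydrodynamic limit of the Vlasov-Stokes equation}, arXiv:2311.01891.
\bibitem{LS} H.-L.~Li and L.-Y.~Shou, \emph{Global existence and vanishing viscosity limit of the compressible Navier-Stokes-Vlasov-Fokker-Planck system in critical spaces}, arXiv:2609.17362.
\bibitem{LX} S.~Li and L.~Xiong, \emph{A rigorous derivation of the Vlasov-Navier-Stokes model from multicomponent Boltzmann equations}, arXiv:2608.27864.
\bibitem{Lions} P.-L.~Lions, \emph{Mathematical topics in fluid mechanics. Vol.~2: Compressible models}, Oxford University Press, 1998.
\bibitem{MV} A.~Mellet and A.~Vasseur, \emph{Global weak solutions for a Vlasov-Fokker-Planck/Navier-Stokes system of equations}, Math. Models Methods Appl. Sci. \textbf{17} (2007), 1039--1063.
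\bibitem{NO} \v S.~Ne\v casov\'a and F.~Oschmann, \emph{Homogenization of the two-dimensional evolutionary compressible Navier-Stokes equations}, arXiv:2210.09070.
\bibitem{Sz} A.-S.~Sznitman, \emph{Topics in propagation of chaos}, Lecture Notes in Math. \textbf{1464}, Springer, 1991, 165--251.
\end{thebibliography}

\end{document}
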